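\documentclass[11pt,a4paper,twoside]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\Rn}{{\mathbb R}^n}
\newcommand{\Cn}{{\mathbb C}^n}
\newcommand{\D}{{\rm d}}
\newcommand{\ddc}{dd^c}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\inc}{\operatorname{inc}}
\newcommand{\sym}{\operatorname{sym}}

\begin{document}

\title{A local obstruction to the approximation of positive closed currents by analytic cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\renewcommand{\thefootnote}{{}}

\footnote{2020 {\em Mathematics Subject Classification.} Primary 32U40, 32C30; Secondary 15A15

{\em Key words and phrases.} Positive closed current, analytic cycle, strongly positive Hodge conjecture, tropical current, mixed discriminant, $L_2$ addition
}

\section{Introduction}

Analytic sets are the first examples of positive closed currents, and it is an old problem to what extent they generate all the others. Lelong \cite{Lel73} asked whether they yield all extremal currents. Demailly \cite{Dem82} showed that they do not, and put forward a weaker statement for projective and for Stein manifolds: every strongly positive closed current that satisfies the necessary cohomological condition should be a weak limit of positive combinations of analytic sets. He proved this in codimension one and showed that the projective case would imply the Hodge conjecture. Babaee and Huh \cite{BH17} found a toric fourfold on which the statement fails, and Adiprasito and Babaee \cite{AB19} gave toric examples in higher dimensions. The argument of \cite{BH17} is global. It applies the Hodge index theorem to the classes of the toric divisors, and thus needs a compact ambient space with enough cohomology. To our knowledge, the problem has remained open for the projective space ${\mathbb P}^n$, for $\Cn$, and for Stein manifolds in general.

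We show that, when dimension and codimension are both at least two, the approximation fails on {\em every} projective manifold and on {\em every} Stein manifold, because it already fails in arbitrarily small balls. On ${\mathbb P}^n$ and $\Cn$, the approximable currents are even nowhere dense. The obstruction is an $L^2$ inequality which holds on all analytic sets but depends nonlinearly on their tangent spaces. To make it survive weak limits, we use a device resembling the one by which Florentin, Milman and Schneider \cite[Lemma 4]{FMS16} characterized the mixed discriminant. An inequality that holds in a distinguished direction is forced to hold in all directions, up to an $\varepsilon$, by the $L_2$ addition of long segments on which the functional in question vanishes. Our main result is Theorem 2.

\section{Statement of the result}

Let $X$ be a complex manifold of dimension $n$, and let $p+q=n$. Forms are smooth and real, $d^c=i(\bar\partial-\partial)$, and analytic subsets of an open set are closed in that set and of pure dimension $p$. We refer to \cite[Ch. III]{Dem12} for the following notions.

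A $(q,q)$-form is {\em strongly positive} if at each point it lies in the convex cone generated by the products $i\ell_1\wedge\bar\ell_1\wedge\dots\wedge i\ell_q\wedge\bar\ell_q$, with complex linear functionals $\ell_j$. It is {\em strictly strongly positive} if at each point it lies in the interior of this cone. The $q$th power of a K\"ahler form has this property. A current of bidegree $(q,q)$ is strongly positive if it is nonnegative on every compactly supported $(p,p)$-form whose restrictions to complex $p$-planes are nonnegative. For currents given by forms, the two definitions agree.

We call a current {\em approximable in} an open set $O\subset X$ if its restriction to $O$ belongs to the weak closure of the set of sums $\sum_j\lambda_j[V_j]$. Here $\lambda_j\ge0$, and $[V_j]$ denotes integration over an analytic subset $V_j$ of $O$. The known positive result, contained in \cite[Th. 1.9]{Dem82}, concerns hypersurfaces.

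\vspace{3mm}

\noindent{\bf Proposition 1.} {\em If $X$ is projective or Stein, then every positive closed current of bidegree $(1,1)$ with integral cohomology class is approximable in $X$.}

\vspace{3mm}

We quote this only for comparison. In the intermediate dimensions, the situation is the opposite one.

\vspace{3mm}

\noindent{\bf Theorem 2.} {\em Let $2\le p\le n-2$, let $\Theta$ be a closed, strictly strongly positive $(q,q)$-form on $X$, and let $O\subset X$ be open and nonempty. Then there are $(q-1,q-1)$-forms $\Psi_k$ and $(p,p)$-forms $\beta_k$ $(k\in{\mathbb N})$, with compact supports in $O$, such that the following holds.\\[1mm]
$\rm (a)$ The forms $\Theta_k=\Theta+\ddc\Psi_k$ are strictly strongly positive and converge weakly to $\Theta$.\\[1mm]
$\rm (b)$ $\int_V\beta_k\ge 0$ for every analytic subset $V$ of $O$.\\[1mm]
$\rm (c)$ $\int_X\Theta_k\wedge\beta_k<0$.\\[1mm]
In particular, none of the forms $\Theta_k$ is approximable in $O$.}

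\vspace{3mm}

By Proposition 1, the assumption $p\le n-2$ cannot be omitted. The assumption $p\ge2$ is needed for our method, and we do not decide the case of curves in dimension $n\ge 3$.

\vspace{3mm}

\noindent{\bf Corollary 3.} {\em Let $2\le p\le n-2$. Every projective manifold and every Stein manifold of dimension $n$ carries a closed, strictly strongly positive $(q,q)$-form with integral cohomology class which is not approximable. On ${\mathbb P}^n$ and on $\Cn$, the approximable currents are nowhere dense, for the weak topology, in the cone of strongly positive closed currents of bidegree $(q,q)$.}

\vspace{3mm}

For the first assertion, apply the theorem to $\Theta=\Omega^q$, where $\Omega$ is a K\"ahler form whose class is integral (zero in the Stein case). For the second, note that every strongly positive closed current is a weak limit of closed, strictly strongly positive forms: one regularizes by convolution over the unitary group or the group of translations, and adds a small multiple of $\Omega^q$. By the theorem, the closed set of approximable currents therefore has a dense complement.

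\section{Centered ellipsoids and polyhedral currents}

From now on, $2\le p\le n-2$. We write $z=x+iy$ for points of $\Cn$, with $x,y\in\Rn$. The open ball with center $0$ and radius $R$ is $B_R$, and ${\rm Gr}$ is the Grassmannian of complex $p$-dimensional subspaces of $\Cn$. With a Hermitian matrix $A$ we associate the form
$$ \omega_A=\frac i2\sum_{j,k}A_{jk}\,dz_j\wedge d\bar z_k, $$
and we put $\omega=\omega_I$. If a function $f$ depends only on $x$, then $\ddc f=\omega_{{\rm Hess} f}$.

For a $(k,k)$-form $\beta$ with $k\le p$ and for $W\in{\rm Gr}$, we define $\tr_W\beta$ by
$$ \beta\wedge\frac{\omega^{p-k}}{(p-k)!}=(\tr_W\beta)\,\frac{\omega^p}{p!}\quad\mbox{on }W. $$
Let $A_W$ be the matrix of the restriction of $\omega_A$ to $W$, in unitary coordinates, and let $|\omega_A|_W$ be its Hilbert--Schmidt norm. Traces of products are mixed discriminants. In particular, $\tr_W\omega_A=\tr A_W$ and
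\begin{equation}\label{1}
\tr_W(\omega_A\wedge\omega_B)=p(p-1)D(A_W,B_W,I,\dots,I)=\tr A_W\tr B_W-\tr(A_WB_W).
\end{equation}

A real positive semidefinite matrix $A$ corresponds to the centered ellipsoid with support function $\langle u,Au\rangle^{1/2}$, and the sum of matrices corresponds to the $L_2$ sum of ellipsoids; see \cite[Sect. 3]{FMS16}. For the segment $[-v,v]$, the trace $\tr_W\omega_A$ is the squared norm of the restriction to $W$ of the functional $z\mapsto\sum_j v_jz_j$. Now let $P\subset\Rn$ be a $p$-dimensional subspace. The unit ball of $P^\perp$ is the $L_2$ sum of $q$ orthogonal segments, and its matrix is the orthogonal projection $Q$ onto $P^\perp$. It follows that
\begin{equation}\label{2}
\tr_W\omega_Q\ge 0,\quad\mbox{with equality if and only if } W=P+iP.
\end{equation}

The currents that we shall use are tropical currents in the sense of Babaee \cite{Bab14} and Babaee and Huh \cite{BH17}, written in logarithmic coordinates. Fix a subspace $L\subset\Rn$ of dimension $p-2$ and finitely many pairs $\{a,b\}$ of linearly independent vectors in $L^\perp$. Each pair defines a {\em cell}
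$$ \sigma=\{sa+tb+l+iy:\ s,t\ge0,\ l\in L,\ y\in\Rn\}. $$
We assume that the relative interior of each cell meets no other cell. Let $P_\sigma$ be the span of $a,b$ and $L$, put $W_\sigma=P_\sigma+iP_\sigma$, and let $Q_\sigma$ be the orthogonal projection onto $P_\sigma^\perp$. Let $m_\sigma$ be $|a\wedge b|$ times the Lebesgue measure on $\sigma$, so that $\D m_\sigma=|a\wedge b|^2\,\D s\,\D t\,\D l\,\D y$. The {\em polyhedral current} of these data is defined by
$$ T(\beta)=\sum_\sigma\int\tr_{W_\sigma}\beta\;\D m_\sigma $$
for compactly supported $(p,p)$-forms $\beta$. It is strongly positive. The next lemma is the balancing condition of \cite{Bab14,BH17}; we include the short proof.

\vspace{3mm}

\noindent{\bf Lemma 4.} {\em Suppose that, for each vector $b$ occurring in a pair, the sum of all vectors paired with $b$ is a multiple of $b$. Then $T$ is closed.}

\vspace{3mm}

\noindent{\em Proof.} Let $(l_1,\dots,l_{p-2})$ be an orthonormal basis of $L$, and write $\ell$ for the list $l_1,il_1,\dots,l_{p-2},il_{p-2}$. The cell of the pair $\{a,b\}$ contributes to $T(\beta)$ the integral of $\beta(a,ia,b,ib,\ell)$ with respect to $\D s\,\D t\,\D l\,\D y$. Let $\gamma$ be a compactly supported $(2p-1)$-form. In $d\gamma(a,ia,b,ib,\ell)$, the derivatives in directions belonging to $L+i\Rn$ have integral zero. The derivatives in the directions $a$ and $b$ give $-J(a,b)-J(b,a)$, where
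$$ J(a,b)=\int_{\Rn}\int_L\int_0^\infty\gamma_{tb+l+iy}(ia,b,ib,\ell)\,\D t\,\D l\,\D y. $$
Since $J(a,b)$ is linear in $a$ and $J(b,b)=0$, the sum over all vectors $a$ paired with a given $b$ vanishes. Thus $T(d\gamma)=0$. \qed

\vspace{3mm}

A continuous function $\Phi:\Cn\times{\rm Gr}\to{\mathbb R}$ with compact support will be called an {\em integrand}. We put
$$ I_T(\Phi)=\sum_\sigma\int\Phi(z,W_\sigma)\,\D m_\sigma(z). $$
An integrand need not come from a form. However, it can be dominated by a form at an arbitrarily small cost. The proof resembles that of \cite[Lemma 4]{FMS16}, and the statement is related to Reshetnyak's continuity theorem \cite{Res68}.

\vspace{3mm}

\noindent{\bf Lemma 5.} {\em Let $T$ be a polyhedral current, and let $\Phi$ be an integrand with support in $B_R\times{\rm Gr}$ and with $I_T(\Phi)<0$. Then there is a $(p,p)$-form $\beta$ with compact support in $B_R$ such that $T(\beta)<0$ and}
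$$ \tr_W\beta(z)\ge\Phi(z,W)\quad\mbox{\em for all }(z,W)\in\Cn\times{\rm Gr}. $$

\noindent{\em Proof.} Let $K\subset B_R$ be the projection of the support of $\Phi$, put $m=\sum_\sigma m_\sigma$ and $C=\max|\Phi|$, and let $\delta>0$. The points of $K$ that lie in the relative interior of no cell form an $m$-null set. We enclose it in an open set $O_0\subset B_R$ with $m(O_0)<\delta$, and we put $\beta_0=C\omega^p/p!$.

Let $w\in K$ be a relatively interior point of a cell $\sigma$. The set of all $W$ with $\Phi(w,W)\ge\Phi(w,W_\sigma)+\delta$ is compact and does not contain $W_\sigma$. By (\ref{2}), the function $\tr_W\omega_{Q_\sigma}$ has a positive lower bound on this set. Hence there is a number $\lambda>0$ with
$$ \Phi(w,W)\le\Phi(w,W_\sigma)+\delta+\lambda\tr_W\omega_{Q_\sigma}\quad\mbox{for all }W\in{\rm Gr}. $$
We choose an open neighborhood $O_w\subset B_R$ of $w$ which meets no other cell and on which $|\Phi(z,W)-\Phi(w,W)|<\delta$ for all $W$. The constant form
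$$ \beta_w=\big(\Phi(w,W_\sigma)+2\delta\big)\frac{\omega^p}{p!}+\lambda\,\omega_{Q_\sigma}\wedge\frac{\omega^{p-1}}{(p-1)!} $$
then satisfies, for $z\in O_w$ and all $W$,
$$ \tr_W\beta_w\ge\Phi(z,W),\qquad \tr_{W_\sigma}\beta_w\le\Phi(z,W_\sigma)+3\delta. $$
The size of $\lambda$ plays no role in the second inequality, again by (\ref{2}).

The set $K$ is covered by $O_0$ and finitely many of the sets $O_w$. Denote the sets of this cover by $O_\nu$ and the corresponding forms by $\beta_\nu$. Choose smooth functions $\phi_\nu\ge0$ with compact supports in $O_\nu$, whose sum is at most $1$ and equals $1$ on $K$. For $\beta=\sum_\nu\phi_\nu\beta_\nu$ we have $\tr_W\beta\ge\sum_\nu\phi_\nu\Phi=\Phi$ and
$$ T(\beta)\le I_T(\Phi)+2C\delta+3\delta\, m(B_R). $$
This is negative for small $\delta$. \qed

\section{Proof of the non-approximation theorem}

We first prove an inequality for analytic sets. It may be regarded as a local substitute for the Hodge index theorem; compare Buchdahl's version of that theorem for $\ddc$-closed forms on compact surfaces \cite{Buc99}. For a smooth real function $g$ and a $(1,1)$-form $\eta$, both with compact support in $\Cn$, and for $c>0$, we define the integrand
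\begin{equation}\label{3}
\Phi(z,W)=\big(g-\tr_W\ddc g-\tr_W\ddc\eta\big)^2+|\eta|_W^2-c\,g^2,
\end{equation}
where the right side is evaluated at $z$.

\vspace{3mm}

\noindent{\bf Lemma 6.} {\em There is a number $c>0$, depending only on $p$, with the following property. If $g$ and $\eta$ have compact supports in $B_R$ and $V$ is an analytic subset of $B_{R+3}$, then}
$$ \int_{V_{\rm reg}}\Phi(z,T_zV)\,\frac{\omega^p}{p!}\ge0. $$

\noindent{\em Proof.} We begin with a smooth situation. Let $(M,\Omega)$ be a K\"ahler manifold of dimension $p$, on which $g$ and $\eta$ are given. Suppose that there is a smooth function $\chi:M\to[0,1]$ with compact support and with $|d\chi|\le1$, which equals $1$ on the supports of $g$ and $\eta$. Traces, norms and volume now refer to $\Omega$, so that $\Delta=\tr\ddc$ is the Laplace--Beltrami operator.

Choose a relatively compact open set $M_0\subset M$ with smooth boundary which contains the support of $\chi$. Let $u$ be the solution of $u-\Delta u=g$ in $M_0$ with zero boundary values; it is smooth up to the boundary. With $\|\cdot\|$ denoting the $L^2$ norm on $M_0$, we have
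$$ \|g\|^2=\|u\|^2+2\|du\|^2+\|\Delta u\|^2. $$
Thus $\|u\|$, $\|du\|$ and $\|\Delta u\|$ are at most $\|g\|$. Put $H=\ddc u$. From (\ref{1}) and Stokes' theorem we get
$$ \|\chi H\|^2-\|\chi\Delta u\|^2=-\int\chi^2H\wedge H\wedge\frac{\Omega^{p-2}}{(p-2)!}
=2\int\chi\, d\chi\wedge d^cu\wedge H\wedge\frac{\Omega^{p-2}}{(p-2)!}. $$
Therefore $\|\chi H\|^2\le\|g\|^2+C_1\|g\|\,\|\chi H\|$, with a constant $C_1$ depending only on $p$, and hence $\|\chi H\|\le(1+C_1)\|g\|$.

Now let $E=g-\Delta g-\tr\ddc\eta$. Integration by parts gives
$$ \int uE=\int(u-\Delta u)g-\int\tr(\eta\wedge H)=\|g\|^2-\int\tr(\eta\wedge\chi H). $$
By (\ref{1}), $|\tr(\eta\wedge H)|\le(p+1)|\eta|\,|H|$. We conclude that $\|g\|\le\|E\|+C_2\|\eta\|$, where $C_2=(p+1)(1+C_1)$. With $c=(1+C_2^2)^{-1}$, this yields
\begin{equation}\label{4}
\|E\|^2+\|\eta\|^2-c\|g\|^2\ge0.
\end{equation}

We turn to the analytic set $V$. By Hironaka's theorem (see \cite{Wlo09}), its singularities over a neighborhood of the closure of $B_{R+2}$ are resolved by finitely many blow-ups of the ambient manifold along smooth centers. Such blow-ups preserve the K\"ahler property over relatively compact subsets. We thus obtain a proper modification $\mu:M\to V\cap B_{R+2}$, where $M$ is a manifold with a K\"ahler form $\Omega_M$. Let $\chi:\Cn\to[0,1]$ be smooth, with compact support in $B_{R+2}$, equal to $1$ on $B_R$, and with $|d\chi|\le1$.

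For $0<t\le1$, the map $\mu$ does not increase lengths with respect to $\Omega_t=\mu^*\omega+t\Omega_M$. Hence (\ref{4}) applies on $(M,\Omega_t)$ to the pullbacks of $g$, $\eta$ and $\chi$. For the same reason, the pointwise norms of the pullbacks of $\eta$, $\ddc g$ and $\ddc\eta$ are bounded independently of $t$. Their supports are compact, and $\Omega_t^p\le\Omega_1^p$. Outside a null set, $\mu$ is biholomorphic onto a subset of full measure of $V_{\rm reg}$, and there $\Omega_t$ converges to the metric induced by $\omega$. As $t\to0$, the assertion follows by dominated convergence. \qed

\vspace{3mm}

We fix this number $c$. Our aim is a closed polyhedral current that violates the inequality of Lemma 6. The underlying phenomenon is the loss of $H^2$ regularity for the Laplacian at a corner of large angle, together with its dual singular function; see \cite{Gri85}.

Let $\Sigma=\{(r,\vartheta):r>0,\ \vartheta\in{\mathbb R}/6\pi{\mathbb Z}\}$ be the threefold cover of the punctured plane, with the flat local coordinates $x_1=r\cos\vartheta$, $x_2=r\sin\vartheta$. For a field $S$ of real symmetric $2\times2$ matrices on $\Sigma$, we put
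$$ \inc S=\partial_2^2S_{11}-2\partial_1\partial_2S_{12}+\partial_1^2S_{22}. $$
If $\sym$ denotes the symmetric part of a matrix, then
\begin{equation}\label{5}
\inc(fI)=\Delta f,\qquad \inc(\sym\nabla Y)=0
\end{equation}
for all smooth functions $f$ and vector fields $Y$.

\vspace{3mm}

\noindent{\bf Lemma 7.} {\em There are a smooth function $f$ and a smooth symmetric matrix field $S$, with compact supports in $\Sigma$, such that the function
$$ \Gamma=(f-\Delta f-\inc S)^2+|S|^2-cf^2 $$
has a negative integral over $\Sigma$.}

\vspace{3mm}

\noindent{\em Proof.} Let $G=K_{1/3}(r)\cos(\vartheta/3)$, where $K_{1/3}$ is the modified Bessel function of the second kind. We use the following standard facts \cite[\S\S 10.25, 10.27, 10.40]{DLMF}. Bessel's equation gives $\Delta G=G$. The function $K_{1/3}$ and its derivative decay exponentially as $r\to\infty$. Finally,
$$ K_{1/3}(r)=r^{-1/3}k_1(r^2)+r^{1/3}k_2(r^2) $$
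with entire functions $k_1,k_2$ that are real on ${\mathbb R}$. In particular, $0<\int_\Sigma G^2<\infty$.

Put $\zeta=x_1+ix_2$. The holomorphic function
$$ F=\tfrac32k_1(0)\,\zeta^{2/3}+\tfrac34k_2(0)\,\zeta^{4/3},\qquad \zeta^{1/3}=r^{1/3}e^{i\vartheta/3}, $$
is single-valued on $\Sigma$. Let $Y=({\rm Re}\,F,{\rm Im}\,F)$ and
$$ h={\rm Re}\,F'=\big(k_1(0)r^{-1/3}+k_2(0)r^{1/3}\big)\cos(\vartheta/3). $$
The Cauchy--Riemann equations give $\sym\nabla Y=hI$. The remainder $G_1=G-h$ satisfies $\Delta G_1=G$, and as $r\to0$ we have
\begin{equation}\label{6}
|Y|=O(r^{2/3}),\qquad |G_1|=O(r^{5/3}),\qquad|\nabla G_1|=O(r^{2/3}).
\end{equation}

Let $\chi:{\mathbb R}\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $0<\delta<1/2$ we put $\chi_\delta=\chi(r/\delta)$ and
$$ f=(1-\chi(\delta r))\,\chi_\delta G,\qquad S=\sym(Y\otimes\nabla\chi_\delta). $$
In the region $r<1/\delta$ we have $fI+S=\chi_\delta G_1I+\sym\nabla(\chi_\delta Y)$. By (\ref{5}), it follows there that
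$$ f-\Delta f-\inc S=\chi_\delta G-\Delta(\chi_\delta G_1)=-2\langle\nabla\chi_\delta,\nabla G_1\rangle-G_1\Delta\chi_\delta. $$
This function and the field $S$ vanish outside the annulus $\delta\le r\le2\delta$, and by (\ref{6}) they are $O(\delta^{-1/3})$. Their $L^2$ norms are therefore $O(\delta^{2/3})$. In the region $r\ge1/\delta$ we have $S=0$, and $|f-\Delta f|$ is at most a fixed multiple of $|G|+|\nabla G|$. Since $f\to G$ in $L^2(\Sigma)$, we obtain $\int_\Sigma\Gamma\to-c\int_\Sigma G^2<0$ as $\delta\to0$. \qed

\vspace{3mm}

Next, we embed a polyhedral copy of $\Sigma$ in ${\mathbb R}^4$ and balance it by cells of small weight.

\vspace{3mm}

\noindent{\bf Lemma 8.} {\em There are a closed polyhedral current $T$ on $\Cn$ and an integrand $\Phi$ of the form $(\ref{3})$ with $I_T(\Phi)<0$.}

\vspace{3mm}

\noindent{\em Proof.} We write $\Rn={\mathbb R}^2\times{\mathbb R}^2\times{\mathbb R}^{p-2}\times{\mathbb R}^{n-p-2}$, denote the first two components of $x$ by $x'$ and $x''$, and take the third factor as $L$. Let $e(\theta)=(\cos\theta,\sin\theta)$. For $0<\varepsilon\le1$ and $j\in{\mathbb Z}/12{\mathbb Z}$ we define
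$$ a_j=\big(e(j\pi/2),\,\varepsilon e(2j\pi/3),\,0,\,0\big),\qquad b_j=\big(0,\,\varepsilon e(2j\pi/3),\,0,\,0\big). $$
Note that $b_{j+3}=b_j$. Let $\sigma_j$ be the cell of the pair $\{a_j,a_{j+1}\}$ and $\tau_j$ the cell of the pair $\{a_j,b_j\}$. The relations
$$ a_{j-1}+a_{j+1}+b_j=0,\qquad a_j+a_{j+3}+a_{j+6}+a_{j+9}=4b_j $$
show that these $24$ pairs satisfy the condition of Lemma 4.

Let $U\subset\Cn$ be the open set of points with $x'=re(\theta)$ and $x''=r'e(\varphi)$, where $r,r'>0$ and $3\varphi-4\theta\notin\pi+2\pi{\mathbb Z}$. At such a point, $3(\varphi-\theta)$ is well defined modulo $6\pi$. There is exactly one $\vartheta\in{\mathbb R}/6\pi{\mathbb Z}$ which is congruent to $\theta$ modulo $2\pi$ and has distance less than $\pi$ from $3(\varphi-\theta)$. Setting $\Lambda(z)=(r,\vartheta)$, we obtain a smooth map $\Lambda:U\to\Sigma$ which lifts the projection $z\mapsto x'$.

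Consider a point of $\sigma_j$ with parameters $(s,t)\ne(0,0)$. We can write $\theta=j\pi/2+\theta_0$ and $\varphi=2j\pi/3+\varphi_0$, with $0\le\theta_0\le\pi/2$ and $0\le\varphi_0\le2\pi/3$. The numbers $4\theta_0$ and $3\varphi_0$ both lie in $[0,\pi)$ if $s>t$, both equal $\pi$ if $s=t$, and both lie in $(\pi,2\pi]$ if $s<t$. Hence $|3\varphi-4\theta|=|3\varphi_0-4\theta_0|<\pi$. The point thus belongs to $U$, and $\vartheta=j\pi/2+\theta_0$. In the same way, the points of $\tau_j$ with $x'\ne0$ belong to $U$ and have $\vartheta=j\pi/2$. It follows that the relative interior of each cell meets no other cell, so that we have defined a closed polyhedral current $T_\varepsilon$. Moreover, the cells $\sigma_j$ lie over the twelve quadrants of $\Sigma$.

Take $f$, $S$ and $\Gamma$ from Lemma 7, and let the supports of $f$ and $S$ be contained in $\{r_0\le r\le r_1\}$, with $r_0>0$. We extend $S$ by zeros to an $n\times n$ matrix. Let $\psi$ be a smooth, compactly supported function of the $2n-2$ real coordinates other than $x'$, with $\psi(0)=1$, and put $\psi_N(z)=\psi(z/N)$ for $N\ge1$. On $U$ we define
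\begin{equation}\label{7}
g=\psi_N\cdot(f\circ\Lambda),\qquad\eta=\psi_N\,\omega_{S\circ\Lambda}.
\end{equation}
The points of the cells which satisfy $r_0\le|x'|\le r_1$ and lie in the support of $\psi_N$ form a compact subset of $U$. We multiply $g$ and $\eta$ by a smooth function with compact support in $U$ which equals $1$ near this subset, and we extend them by zero. At points of the cells with $x'\neq 0$, this does not change their germs, and near points with $x'=0$ they vanish. Their supports lie in a ball which is independent of $\varepsilon$. Let $\Phi$ be the integrand (\ref{3}).

We fix $N$ and let $\varepsilon\to0$. By (\ref{7}), the values of $\Phi$ at points of the cells are bounded independently of $\varepsilon$. Since $|a_j\wedge b_j|=\varepsilon$, the cells $\tau_j$ contribute $O(\varepsilon)$ to $I_{T_\varepsilon}(\Phi)$. Along $\sigma_j$, the germs of $g$ and $\eta$ are given by the branches of $f$ and $S$ over the $j$th quadrant, and these do not depend on $\varepsilon$. Further, $|a_j\wedge a_{j+1}|\to1$, and $W_{\sigma_j}$ converges to $W_0={\mathbb C}^2\times\{0\}\times{\mathbb C}^{p-2}\times\{0\}$. Dominated convergence in the parameters $s,t,l,y$ gives
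\begin{equation}\label{8}
\lim_{\varepsilon\to0}I_{T_\varepsilon}(\Phi)=\int_{\Sigma\times L\times\Rn}\Phi_N.
\end{equation}
Here $\Phi_N$ is the expression (\ref{3}), formed with the local branches of $\psi_Nf$ and $\psi_N\omega_S$ and evaluated at $z=(x',0,l,0)+iy$ and $W=W_0$.

For these branches we have $\tr_{W_0}\ddc f=\Delta f$ and $|\omega_S|_{W_0}=|S|$. Applying (\ref{1}) to each entry of $S$, we also find that $\tr_{W_0}\ddc\omega_S=\inc S$. The first and second derivatives of $\psi_N$ are $O(1/N)$. Therefore $\Phi_N=\psi_N^2\Gamma+O(1/N)$ uniformly, and $\Phi_N$ vanishes outside a set of measure $O(N^{n+p-2})$. Thus
$$ \lim_{N\to\infty}N^{-(n+p-2)}\int_{\Sigma\times L\times\Rn}\Phi_N=\int_\Sigma\Gamma\,\cdot\int_{L+i\Rn}\psi^2<0. $$
We choose $N$ so large that the right side of (\ref{8}) is negative, and then $\varepsilon$ sufficiently small. \qed

\vspace{3mm}

It remains to combine the lemmas and to transplant the example to $X$.

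Let $T$ and $\Phi$ be as in Lemma 8, with the supports of $g$ and $\eta$ in $B_R$, and let $\beta$ be the form provided by Lemma 5. By Lemma 6, $\int_V\beta\ge0$ for every analytic subset $V$ of $B_{R+3}$, whereas $T(\beta)<0$. Convolution with a sufficiently concentrated nonnegative kernel turns $T$ into a closed, strongly positive form and preserves the last inequality. After a dilation, we obtain for each $R_0>0$ a closed, strongly positive $(q,q)$-form $\Xi$ on $\Cn$ and a $(p,p)$-form $\beta$ with compact support in $B_{R_0}$ such that
\begin{equation}\label{9}
\int\Xi\wedge\beta<0,\qquad\int_V\beta\ge0\quad\mbox{for all analytic subsets $V$ of }B_{R_0}.
\end{equation}

Now let $\Theta$ and $O$ be as in the theorem. We choose holomorphic coordinates centered at a point of $O$ and regard $\Theta(0)$ as a constant form on $\Cn$. The finite sums of forms $\omega_A^q$ with positive definite Hermitian $A$ constitute a dense convex subset of the strongly positive cone, and such a subset contains the interior of the cone. Hence
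$$ \Theta(0)=\sum_j(\ddc\rho_j)^q $$
with finitely many positive definite Hermitian quadratic forms $\rho_j$. Choose $t>0$ so that the sets $\{\rho_j\le3t\}$ are contained in $B_1$. Let $\kappa:{\mathbb R}\to{\mathbb R}$ be smooth, convex and nondecreasing, with $\kappa(s)=2t$ for $s\le t$ and $\kappa(s)=s$ for $s\ge3t$. The form
$$ \Xi_0=\sum_j\big(\ddc(\kappa\circ\rho_j)\big)^q $$
is strongly positive and vanishes on some ball $B_{R_0}\subset B_1$. Since $\kappa\circ\rho_j-\rho_j$ has compact support in $B_1$, the difference $\Xi_0-\Theta(0)$ is $\ddc$ of a form with compact support in $B_1$.

For this $R_0$, take $\Xi$ and $\beta$ as in (\ref{9}). By the $\ddc$-lemma on $\Cn$, we can write $\Xi=\ddc\Upsilon$. Let $\xi$ be a smooth function with compact support in $B_2$ which equals $1$ on $B_1$. For small $s>0$, the form $\Xi_1=\Xi_0+s\,\ddc(\xi\Upsilon)$ is strongly positive, because on $B_1$ it equals $\Xi_0+s\Xi$, and elsewhere it is a uniformly small perturbation of $\Theta(0)$. It satisfies $\int\Xi_1\wedge\beta=s\int\Xi\wedge\beta<0$. For small $s'>0$, the form
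$$ \Xi_2=(1-s')\Xi_1+s'\Theta(0) $$
is strictly strongly positive and still satisfies $\int\Xi_2\wedge\beta<0$. By construction, $\Xi_2=\Theta(0)+\ddc\Psi$, where $\Psi$ has compact support in $B_2$.

Finally, let $h_k(z)=kz$. For large $k$, the forms $\Psi_k=k^{-2q}h_k^*\Psi$ and $\beta_k=h_k^*\beta$ have compact supports in the coordinate ball $B_{2/k}\subset O$, and we extend them by zero to $X$. Assertion (b) follows from (\ref{9}). For $\Theta_k=\Theta+\ddc\Psi_k$ we have
$$ k^{2q}(h_k^{-1})^*\Theta_k=k^{2q}(h_k^{-1})^*\Theta+\ddc\Psi\longrightarrow\Xi_2 $$
uniformly on the closure of $B_2$. Hence, for large $k$, the form $\Theta_k$ is strictly strongly positive and satisfies (c). The coefficients of $\Theta_k-\Theta$ are uniformly bounded and vanish outside $B_{2/k}$, so that $\Theta_k\to\Theta$ weakly. Discarding finitely many indices, we obtain Theorem 2. \qed

\begin{thebibliography}{99}

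\bibitem{AB19} K. Adiprasito and F. Babaee, Convexity of complements of tropical varieties, and approximations of currents. {\em Math. Ann.} {\bf 373} (2019), 237--251.

\bibitem{Bab14} F. Babaee, {\em Complex Tropical Currents.} Ph.D. thesis, Universities of Bordeaux and Padova, 2014.

\bibitem{BH17} F. Babaee and J. Huh, A tropical approach to a generalized Hodge conjecture for positive currents. {\em Duke Math. J.} {\bf 166} (2017), 2749--2813.

\bibitem{Buc99} N. Buchdahl, On compact K\"ahler surfaces. {\em Ann. Inst. Fourier} {\bf 49} (1999), 287--302.

\bibitem{Dem82} J.-P. Demailly, Courants positifs extr\'emaux et conjecture de Hodge. {\em Invent. Math.} {\bf 69} (1982), 347--374.

\bibitem{Dem12} J.-P. Demailly, {\em Complex Analytic and Differential Geometry.} Online book, Institut Fourier, Grenoble, 2012.

\bibitem{FMS16} D. Florentin, V. D. Milman and R. Schneider, A characterization of the mixed discriminant. {\em Proc. Amer. Math. Soc.} {\bf 144} (2016), 2197--2204.

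\bibitem{Gri85} P. Grisvard, {\em Elliptic Problems in Nonsmooth Domains.} Pitman, Boston, 1985.

\bibitem{Lel73} P. Lelong, \'El\'ements extr\'emaux sur le c\^one des courants positifs ferm\'es. In: {\em S\'eminaire Pierre Lelong (Analyse) 1971--1972}, Lecture Notes in Math. {\bf 332}, Springer, Berlin, 1973, pp. 112--131.

\bibitem{DLMF} F. W. J. Olver et al. (eds.), {\em NIST Handbook of Mathematical Functions.} Cambridge University Press, Cambridge, 2010.

\bibitem{Res68} Yu. G. Reshetnyak, Weak convergence of completely additive vector functions on a set. {\em Siberian Math. J.} {\bf 9} (1968), 1039--1045.

\bibitem{Wlo09} J. W{\l}odarczyk, Resolution of singularities of analytic spaces. In: {\em Proceedings of G\"okova Geometry-Topology Conference 2008}, G\"okova, 2009, pp. 31--63.

\end{thebibliography}

\end{document}
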